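# Chern–Simons factorization algebras and links in 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Costello, Francis, and Gwilliam showed that the factorization homology trace for the $\mathcal E_3$-algebra $A$ of perturbative Chern–Simons theory recovers the Reshetikhin–Turaev invariants of links in $\mathbb R^3$. We determine this trace in every compact 3-manifold. If $M$ is connected and framed, the trace induces an isomorphism
$$\widehat{\mathrm{Sk}}(M)\;\cong\;H^{\dim\mathfrak g}\Big(\int_M A\Big)$$
from the quantum group skein module, completed at the trivial flat connection, onto the top cohomology of factorization homology. For links in a rational homology sphere, we deduce that the trace equals the perturbative Reshetikhin–Turaev invariant defined by surgery.

**Contents.** 1. Introduction. 2. Recollections on quantum groups and filtered observables. 3. Ribbon graphs and factorization homology. 4. Handlebodies and their observables. 5. Attaching handles. 6. Wilson loops in rational homology spheres.

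## 1. Introduction

Witten's account of the Jones polynomial [Wit] was never confined to the 3-sphere. It assigns an expected value to a Wilson operator in any closed 3-manifold, and it predicts how this value changes under surgery. Reshetikhin and Turaev first built invariants of links in $\mathbb R^3$ from quantum groups [RT1], and then used surgery to reach other manifolds [RT2].

On a rational homology sphere the trivial flat connection is isolated, and its contribution should be a power series in $\hbar$. Ohtsuki, Rozansky, and Lê extracted such series from the surgery formula [Oht, Roz, Lê]. In effect, the sum over colors of the surgery link becomes a formal Gaussian integral.

Costello, Francis, and Gwilliam [CFG] treat the field theory directly. They quantize Chern–Simons theory to a filtered $\mathcal E_3$-algebra $A$, and they attach a perfect $A$-module to each finite-dimensional representation $V$ of the quantum group. A framed link in any framed 3-manifold then has a trace
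$$\int_{K\subset M}\mathrm{tr}(V)\;\in\;H^0\Big(\int_M A\Big).$$
Their main theorem identifies this trace with the Reshetikhin–Turaev invariant when $M=\mathbb R^3$. In this paper we identify it for every compact $M$.

### 1.1. A larger dictionary and the central results

Let $\mathfrak g$ be a complex semisimple Lie algebra of dimension $d$, and put $R=\mathbb C[\![\hbar]\!]$. In a general 3-manifold a link does not evaluate to a scalar. Its Reshetikhin–Turaev invariant is its class in the skein module $\mathrm{Sk}(M)$, which is spanned by colored ribbon graphs modulo the local relations of the quantum group. The dictionary we establish is

> networks of Wilson lines in $M$ $\longleftrightarrow$ the skein module $\mathrm{Sk}(M)$,
>
> expansion around the trivial connection $\longleftrightarrow$ a completion $\widehat{\mathrm{Sk}}(M)$.

The completion is defined in Sections 4 and 5, without reference to $A$.

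The group $H^d(A)$ is free of rank one over $R$. Fix a generator $\Omega$, a lift of the product of all the ghosts. We write $\mathrm{tr}_\Omega(\Gamma)$ for the trace of a graph $\Gamma$ with $\Omega$ inserted at a point away from $\Gamma$.

**Theorem 1.1.** *Let $M$ be a compact connected framed 3-manifold, with or without boundary. The trace of links extends to an $R$-linear map $\mathrm{tr}\colon\mathrm{Sk}(M)\to H^0(\int_MA)$, and the following hold.*

1. *The complex $\int_MA$ has no cohomology above degree $d$, and $\mathrm{tr}_\Omega$ induces an isomorphism*
$$\widehat{\mathrm{Sk}}(M)\xrightarrow{\ \cong\ }H^d\Big(\int_MA\Big).$$
2. *If $\partial M\neq\emptyset$, then $\mathrm{tr}$ induces a split injection $\widehat{\mathrm{Sk}}(M)\to H^0(\int_MA)$. It is an isomorphism if in addition $H_2(M;\mathbb Q)=0$.*

Now let $M$ be a rational homology sphere, and let $M^\circ$ be the complement of an open ball. Write $Z_V(K\subset M)\in R$ for the perturbative Reshetikhin–Turaev invariant of a colored framed link, normalized to be $1$ on the empty link. It is the Le–Murakami–Ohtsuki (LMO) invariant of $(M,K)$ divided by that of $M$, evaluated in the weight system of $\mathfrak g$. Section 6 recalls the definition.

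**Theorem 1.2.** *For any framing of $M^\circ$ we have $H^0(\int_{M^\circ}A)=R$, and every colored framed link $K\subset M^\circ$ satisfies*
$$\int_{K\subset M^\circ}\mathrm{tr}(V)=Z_V(K\subset M).$$
*For any framing of the closed manifold $M$, the module $H^d(\int_MA)$ is free on $\Omega$, and $\mathrm{tr}_\Omega(K)=Z_V(K\subset M)\,\Omega$.*

The link identity of [CFG] is the case $M=S^3$ of the first assertion.

### 1.2. From knot polynomials to surgery formulas

Theorem 1.2 expresses the trace through link polynomials in $\mathbb R^3$. Let $V(\lambda)$ be the irreducible representation of highest weight $\lambda-\rho$, and let $\dim_q$ denote quantum dimension.

**Corollary 1.3.** *Suppose that $M$ is obtained by surgery on a link $L$ with linking matrix $\mathrm{diag}(f_1,\dots,f_m)$, where all $f_i\ne0$. Let $L^0$ be the same link with zero framings, colored by $V(\lambda_1),\dots,V(\lambda_m)$. Then for any colored framed link $K\subset\mathbb R^3\setminus L$,*
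$$\int_{K\subset M^\circ}\mathrm{tr}(V)=\frac{\big\langle \mathrm{RT}(L^0\cup K)\prod_i\dim_qV(\lambda_i)\big\rangle_{\mathfrak h}}{\big\langle \mathrm{RT}(L^0)\prod_i\dim_qV(\lambda_i)\big\rangle_{\mathfrak h}}.$$
*Here $\langle P\rangle_{\mathfrak h}=\exp\big(-\sum_i\Delta_i/(2f_i\hbar)\big)P\big|_{\lambda=0}$, and $\Delta_i$ is the Laplacian in the variable $\lambda_i\in\mathfrak h^*$.*

Up to normalization, the denominator is the series of Ohtsuki and Lê. Every rational homology sphere has a diagonal presentation after connected sum with lens spaces [Oht]. That operation does not change the trace, by naturality, so the corollary covers all cases.

### 1.3. Why does the skein module sit in top degree?

Perturbation theory introduces ghosts for the constant gauge transformations. To get a number from a path integral, one must saturate their Berezin integral, and inserting $\Omega$ does this.

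Algebraically, $H^d(\mathfrak g,-)$ is the functor of coinvariants, so it is right exact. A skein module is given by generators and relations, so it is also a right exact construction. We will match the two on handlebodies, and then show that a 2-handle imposes the same relations on both.

### 1.4. Earlier work

From [CFG] we use only the construction of $A$ and its modules, stated as Theorem 2.3 below. We do not use their theorem on links, the Tangle Hypothesis, or beta factorization homology.

Markarian had earlier used factorization homology of Weyl $n$-algebras to define invariants of 3-manifolds and of knots in $\mathbb R^3$, and he computed the invariant of the unknot [Mar]. Moshayedi [Mos] sets out a conjectural program comparing perturbative and Reshetikhin–Turaev invariants of 3-manifolds.

Skein theory is known to compute factorization homology of *surfaces* with coefficients in a ribbon *category* [BBJ, Coo]. Our description of skeins in a handlebody by functions on $G^n$ is the standard one from that subject; see also [GJS]. Bai [Bai] develops derived skein modules of 3-manifolds, again with categorical coefficients. Completions of skein algebras at the trivial representation are due, for the Kauffman bracket, to Tsuji [Tsu].

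The invariant $Z_V(K\subset M)$ comes from [LMO, BGRT, CHM]. Its reduction to the Cartan subalgebra, which gives Corollary 1.3, follows Kuriya–Le–Ohtsuki [KLO] and uses an idea of Bar-Natan–Lawrence [BL]. The new results are the comparisons with $\int_MA$.

**Remark 1.4.** Everything here concerns the trivial flat connection. We make no claim about the other flat connections, and we do not determine the lower cohomology of $\int_MA$ in general.

### 1.5. Outline of the sections

Section 2 fixes the algebraic input. Section 3 defines the trace of a ribbon graph and proves the skein relations. Section 4 treats handlebodies, and Section 5 proves Theorem 1.1. Section 6 proves Theorem 1.2 and Corollary 1.3.

## 2. Recollections on quantum groups and filtered observables

We state here the facts that we import, together with two lemmas that let us compute on the associated graded.

### 2.1. The ribbon category

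Let $G$ be the simply connected group of $\mathfrak g$. Fix $t\in(\mathrm{Sym}^2\mathfrak g)^{\mathfrak g}[\![\hbar]\!]$, nondegenerate modulo $\hbar$, and fix a rational Drinfeld associator $\Phi$. We use $t$ as the inner product on $\mathfrak g^*$.

Drinfeld's ribbon category $\mathcal C$ has the finite-dimensional $\mathfrak g$-modules as objects, and its morphism modules are $\mathrm{Hom}_{\mathfrak g}(V,W)\otimes R$. Its associator is $\Phi(\hbar t_{12},\hbar t_{23})$, and its braiding is the flip composed with $e^{\hbar t/2}$. Its twist $\theta$ acts on $V(\lambda)$ by $e^{\hbar(|\lambda|^2-|\rho|^2)/2}$.

For constant $t$, this category is equivalent to that of finite-rank topologically free modules over the Drinfeld–Jimbo algebra [Dri]. Allowing $t$ to vary accounts for levels that depend on $\hbar$.

The Reshetikhin–Turaev functor $\mathrm{RT}$ of $\mathcal C$ is the Kontsevich integral followed by the weight system of $(\mathfrak g,\hbar t)$ [LM; Kas, Ch. XX]. Since a chord has two ends, we have the following property.

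> **(∗)** Any composite of associators, braidings, twists, and duality maps is the corresponding classical map, corrected by a series $1+\sum_{j\ge1}\hbar^jD_j$. Each $D_j$ is a sum of products of at most $2j$ elements of $\mathfrak g$, acting on tensor factors.

### 2.2. Filtered complexes

Let $\mathcal V$ be the $\infty$-category of $R$-modules in complete filtered cochain complexes $X=F^0X\leftarrow F^1X\leftarrow\cdots$, where $\hbar$ has weight $2$. We filter $H^i(X)$ by the images of the groups $H^i(F^kX)$. The functor
$$\overline{\mathrm{gr}}\,X=\mathrm{gr}(X/\hbar)$$
is symmetric monoidal and preserves colimits. Say that $X$ has *finite type* if $\overline{\mathrm{gr}}\,X$ has finite-dimensional total cohomology in each weight.

An inverse limit of finite-dimensional vector spaces is called *linearly compact*. By duality, a continuous linear bijection between such spaces is a homeomorphism.

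**Lemma 2.1.** *Let $X$ have finite type.*

1. *The module $H^i(X)=\varprojlim H^i(X/F^k)$ is linearly compact and $\hbar$-adically complete. It vanishes if $H^i(\overline{\mathrm{gr}}\,X)=0$.*
2. *If $H^{i-1}(X/\hbar)=H^{i+1}(X/\hbar)=0$, then $H^i(X)$ is torsion-free and $H^i(X)/\hbar=H^i(X/\hbar)$.*

*Proof.* There are cofiber sequences $\mathrm{gr}^{k-2}X\xrightarrow{\hbar}\mathrm{gr}^kX\to\overline{\mathrm{gr}}^kX$. They exhibit $X/F^k$ as a finite iterated extension of the complexes $\overline{\mathrm{gr}}^jX$. Its cohomology is therefore finite-dimensional, and is killed by a power of $\hbar$. The Mittag-Leffler condition gives (1).

For (2), use the exact sequences
$$0\to H^j(X)/\hbar\to H^j(X/\hbar)\to \ker\big(\hbar\mid H^{j+1}(X)\big)\to0 .$$
Taking $j=i-1$ shows that $H^i(X)$ is torsion-free. Taking $j=i+1$ and using completeness gives $H^{i+1}(X)=0$. The case $j=i$ then gives the last claim. ∎

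### 2.3. The algebra of observables

Filter $C^*(\mathfrak g,V)$ by cochain degree. Left modules over an $\mathcal E_3$-algebra form an $\mathcal E_2$-monoidal $\infty$-category [Lur, §§4.8.5, 5.1.2]. A configuration of $k$ discs in a disc gives an algebra map $A^{\otimes k}\to A$, and the corresponding tensor product is base change along this map.

**Definition 2.2.** A *Chern–Simons algebra* is an $\mathcal E_3$-algebra $A$ in $\mathcal V$ together with:

- an equivalence $A/\hbar\simeq C^*(\mathfrak g)$ of filtered $\mathcal E_3$-algebras;
- an $R$-linear braided monoidal functor $V\mapsto\widetilde V$ from $\mathcal C$ to the homotopy category of perfect left $A$-modules, which reduces modulo $\hbar$ to the monoidal functor $V\mapsto C^*(\mathfrak g,V)$.

**Theorem 2.3** ([CFG, Theorem 1.1 and §§3–4]). *Each BV quantization of Chern–Simons theory gives a Chern–Simons algebra for some $t$, and the Drinfeld–Jimbo quantum group arises in this way.*

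From now on, $A$ is any Chern–Simons algebra. We have $H^0(\mathfrak g)\cong H^d(\mathfrak g)\cong\mathbb C$ and $H^1(\mathfrak g)=H^{d-1}(\mathfrak g)=0$. Lemma 2.1 therefore gives $H^0(A)=R$ and $H^d(A)=R\,\Omega$.

For a compact framed manifold $N$, we write $\int_NA$ for the factorization homology of its interior. A *framed embedding* is an embedding together with a homotopy between the two framings of its source. We use two results of [AF]:

- Factorization homology satisfies $\otimes$-excision.
- For a commutative algebra $B$, it is naturally the tensor $N\otimes B$ of $B$ with the space $N$, formed in commutative algebras.

**Lemma 2.4.** *There is a natural equivalence $\overline{\mathrm{gr}}\int_NA\simeq\mathrm{Sym}(C_*(N)\otimes\mathfrak g^*[-1])$. For connected based $N$, this complex is*
$$\mathrm{Sym}(\mathfrak g^*[-1])\otimes\mathrm{Sym}\big(\widetilde C_*(N)\otimes\mathfrak g^*[-1]\big).\tag{2.1}$$
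*Consequently $\int_NA$ has finite type, and for connected $N$ it has no cohomology above degree $d$. A framed embedding that is a rational homology equivalence induces an equivalence on $\int A$.*

*Proof.* The functor $\overline{\mathrm{gr}}$ commutes with factorization homology. The algebra $\overline{\mathrm{gr}}\,A$ is the free commutative algebra on $\mathfrak g^*[-1]$, which gives the formula.

The first factor of (2.1) lies in degrees $0,\dots,d$. The second lies in degrees $\le0$, because $H_i(N)$ contributes generators of degree $1-i$. Now apply Lemma 2.1, both to $\int_NA$ and to the cofiber of the map induced by an embedding. ∎

## 3. Ribbon graphs and factorization homology

Our goal in this section is to extend the trace from links to skeins.

A *marked manifold* is a compact framed 3-manifold with finitely many disjoint discs in its boundary. Each disc is incoming or outgoing, and is colored by an object of $\mathcal C$. Its collar is identified with the bottom or the top, respectively, of the standard framed cube.

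We use $\mathcal C$-colored ribbon graphs with coupons, as in [Tur, Ch. I]. Every edge runs from the top of a coupon, or an incoming disc, to the bottom of a coupon, or an outgoing disc. Every closed component contains a coupon. Inserting identity and duality coupons puts any ribbon graph in this form.

The *skein module* $\mathrm{Sk}(N)$ is spanned over $R$ by isotopy classes of such graphs. We impose $\sum a_i\Gamma_i=0$ whenever the $\Gamma_i$ agree outside an embedded cube $Q$ and $\sum a_i\mathrm{RT}(\Gamma_i\cap Q)=0$.

The complex $\int_NA$ has a left $A$-action for each incoming disc and a right action for each outgoing disc. Set
$$S(N)=\Big(\bigotimes_{\rm in}\widetilde V^\vee\Big)\otimes_{A^{\otimes\rm in}}\int_NA\;\otimes_{A^{\otimes\rm out}}\Big(\bigotimes_{\rm out}\widetilde V\Big),$$
where each disc contributes the module for its own color. With no marked discs, $S(N)=\int_NA$.

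**Proposition 3.1.** *There is an $R$-linear map $\mathrm{tr}\colon\mathrm{Sk}(N)\to H^0S(N)$, compatible with disjoint unions and framed embeddings. On framed links it is the trace of [CFG].*

We first define the trace for graphs compatible with the framing of $N$. We then compute it in a cube, and finally remove the compatibility condition.

### 3.1. Spin graphs

There are three operations on the complexes $S(N)$.

- Disjoint union corresponds to tensor product.
- A framed embedding that respects the marked discs induces a map. Up to homotopy, this map depends only on the framed isotopy class relative to the discs.
- Suppose $N'$ is obtained from $N$ by gluing an outgoing disc to an incoming disc of the same color. Excision gives $\int_{N'}A\simeq\int_NA\otimes_{A\otimes A^{\rm op}}A$. The evaluation $\widetilde V\otimes\widetilde V^\vee\to A$ then induces a map $S(N)\to S(N')$.

Gluings along different discs commute. They also commute with embeddings, by naturality of excision.

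Let $Q$ be the standard cube, with a row of discs colored $V_i$ on the bottom and a row colored $W_j$ on top. The definition of the tensor product of modules gives
$$S(Q)\simeq\mathrm{Hom}_A\big(\widetilde V_1\otimes_A\cdots\otimes_A\widetilde V_k,\ \widetilde W_1\otimes_A\cdots\otimes_A\widetilde W_l\big).$$
Placing cubes side by side corresponds to the tensor product of morphisms. Stacking cubes corresponds to composition, because base change preserves duals and evaluation maps.

Let $\Gamma\subset N$ be a ribbon graph. Its thickening $T$ is a union of standard cubes, one for each coupon and one for each edge. Label each edge cube by the identity. Gluing all the labels gives a class $[\Gamma]\in H^0S(T)$.

The standard framing of $T$ and the framing of $N$ differ by a map $\delta\colon T\to SO(3)$, which is trivial on the marked discs of $N$. To make $T\to N$ a framed embedding, we must give a nullhomotopy of $\delta$ relative to these discs. Now $T$ retracts onto a graph, and $\mathrm{Spin}(3)$ is 2-connected. Up to homotopy, such a nullhomotopy is therefore the same as a lift of $\delta$ to $\mathrm{Spin}(3)$ that equals $1$ on the marked discs.

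**Definition 3.2.** A *spin graph* is a ribbon graph with such a lift. Its *trace* is the image of $[\Gamma]$ in $H^0S(N)$.

For a knot with one identity coupon, $[\Gamma]$ is the image of the identity under $\widetilde V^\vee\otimes_A\widetilde V\to \mathrm{HH}_*(A)$. This is the class $\mathrm{tr}(V)$. Thus Definition 3.2 extends the definition in [CFG, §2].

The trace is invariant under isotopy of spin graphs. It is also *local*, in the following sense. Suppose a framed cube $Q\subset N$ meets $\Gamma$ in a spin graph $\Gamma_Q$. Then $T\to N$ factors through $Q\cup T$. Hence $\mathrm{tr}(\Gamma)$ is the image of $\mathrm{tr}(\Gamma_Q)$ under a linear map that depends only on the data outside $Q$.

### 3.2. The trace in a cube

The next argument is a form of the familiar turning-number calculus for tangles; compare [Shu].

**Lemma 3.3.** *The trace of a spin graph $\Gamma$ in the standard cube is the image of $\mathrm{RT}(\Gamma)$ under the functor $V\mapsto\widetilde V$.*

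*Proof.* Call a graph *progressive* if its coupons are upright and its edges ascend with the blackboard framing. In this case $\delta$ takes values in a contractible set, and we use the lift through $1$.

A progressive graph is built from coupons and crossings by stacking and juxtaposition. The claim holds for coupons by definition. A crossing is the track of a path of configurations of two discs. Pushing this path out through the top of the cube identifies its trace with transport of the tensor product along the path. That transport is the definition of the braiding. Since our functor is braided monoidal, the claim holds for all progressive graphs.

Now let $\Gamma$ be arbitrary. Isotope it to a generic blackboard diagram with upright coupons. Rotating a coupon through $2\pi$ changes the sign of its lift, so we may assume that the lift is $1$ on every coupon.

Along an edge, $\delta$ is a loop of planar rotations whose degree is the turning number of the edge. Since this loop lifts, the turning number is even. Two curls with the same sense of rotation and opposite crossings can be inserted by an isotopy, and they change the turning number by $\pm2$. We may therefore assume that every edge has turning number zero.

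The extrema of an edge now form a sequence of clockwise and counterclockwise half-turns, with equally many of each. There is a planar arc with the same sequence, obtained from a straight arc by repeatedly inserting zigzags. To see this, delete an adjacent pair of opposite half-turns and use induction.

Replace the extrema of this planar arc by duality coupons, reversing and dualizing its descending segments. The result is a progressive graph, and its value is the identity by the zigzag identities. Insert it into a short straight piece of the edge. By locality and the progressive case, neither $\mathrm{tr}(\Gamma)$ nor $\mathrm{RT}(\Gamma)$ changes.

Finally, slide the new coupons along the band of the edge until they occupy its extrema. After doing this for every edge, we have a progressive graph. Its lift is the preferred one, since the lift is still $1$ on the original coupons and on the marked discs. ∎

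### 3.3. The skein relations

*Proof of Proposition 3.1.* Suppose that spin graphs $\Gamma_i$ agree, together with their lifts, outside a cube $Q$. We claim that
$$\sum a_i\mathrm{RT}(\Gamma_i\cap Q)=0\quad\Longrightarrow\quad\sum a_i\mathrm{tr}(\Gamma_i)=0.\tag{3.1}$$
Choose a lift over $Q$. It may differ by a sign from the lift of the graphs at a point where a strand crosses $\partial Q$. If so, put a full twist in that strand just inside $Q$, and the opposite twist just outside. This isotopy corrects the sign, and it composes every $\mathrm{RT}(\Gamma_i\cap Q)$ with the same isomorphism. Once all signs agree, (3.1) follows from locality and Lemma 3.3.

Now let $\Gamma$ be any ribbon graph. A *model* of $\Gamma$ is a spin graph obtained by inserting, on its edges, pairs consisting of a positive full twist and a coupon $\theta^{-1}$. Models exist: choose lifts at the coupons, and insert one pair on each edge over which the lift fails to extend. Define $\mathrm{tr}(\Gamma)$ to be the trace of a model.

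This does not depend on the model. To change the lift at one coupon, insert a pair on each of its legs, inside a cube around that coupon. Two models with the same lifts at all original coupons differ only inside cubes around the edges. By (3.1), neither kind of change affects the trace.

Lifts can be carried along isotopies, so the trace is an isotopy invariant. The graphs in a skein relation have models that agree outside the cube, so (3.1) gives the skein relations. Compatibility with disjoint unions and embeddings follows from the construction. ∎

Let $M$ be connected, with no marked discs. Choose a framed ball disjoint from the thickening $T$ of a model of $\Gamma$. Define $\mathrm{tr}_\Omega(\Gamma)$ to be the image of $[\Gamma]\otimes\Omega$ under $T\sqcup D^3\to M$.

The choice of ball is immaterial, because $M\setminus T$ is connected. We can also keep the ball away from any given skein relation. We thus obtain a map
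$$\mathrm{tr}_\Omega\colon \mathrm{Sk}(M)\to H^d\Big(\int_MA\Big),$$
natural for framed embeddings.

If $\partial M\ne\emptyset$, we may place the ball in a collar. The embedding $M\sqcup D^3\to M$ then defines multiplication by $\Omega$ on $H^*(\int_MA)$, and $\mathrm{tr}_\Omega=\Omega\cdot\mathrm{tr}$.

## 4. Handlebodies and their observables

Let $H=\Sigma\times[0,1]$, where $\Sigma$ is a square with $n$ bands attached to its top side. Give $H$ any framing. Let $\mathcal O=\mathcal O(G^n)$, with $G$ acting by conjugation. Write $\mathfrak n\subset\mathcal O$ for the ideal of the identity and $\widehat{\mathcal O}$ for the $\mathfrak n$-adic completion.

**Proposition 4.1.** *The maps $\mathrm{tr}$ and $\mathrm{tr}_\Omega$ induce isomorphisms of linearly compact $R$-modules*
$$H^0\Big(\int_HA\Big)\xleftarrow{\ \cong\ }\widehat{\mathrm{Sk}}(H)\xrightarrow{\ \cong\ }H^d\Big(\int_HA\Big).$$
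*All three are isomorphic to $\widehat{\mathcal O}^{\mathfrak g}[\![\hbar]\!]$.*

We first define the completion. The proof then has two ingredients: a computation modulo $\hbar$, and a continuity estimate.

### 4.1. The filtration on skeins

It is convenient to allow one external leg. Mark an incoming disc of color $U$ over the bottom side of the square. Write $\mathrm{Sk}(H;U)$ for the skein module, and $S(H;U)=\mathrm{Hom}_A(\widetilde U,\int_HA)$. When $U$ is the unit object, these are $\mathrm{Sk}(H)$ and $\int_HA$.

A morphism $f\colon U\to\bigotimes_{i=1}^nV_i^*\otimes V_i$ determines a graph $s(f)$. Put the coupon $f$ in the square, and join its $i$th pair of legs by a strand of color $V_i$ along the $i$th band. The morphism $f$ also determines, by matrix coefficients, an equivariant map $U\to\mathcal O$.

Decomposing the $V_i$ into irreducibles, and sliding the resulting coupons along the bands, shows that $s(f)$ depends only on this equivariant map. By the Peter–Weyl theorem we obtain
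$$s\colon\mathrm{Hom}_G(U,\mathcal O)\otimes R\to\mathrm{Sk}(H;U).$$
This map is surjective. Given a graph, move its coupons into the square, fuse the strands in each band into one, and evaluate what lies in the square.

**Definition 4.2.** With the convention that $\mathfrak n^j=\mathcal O$ for $j\le0$, put
$$F^k\mathrm{Sk}(H;U)=s\Big(\sum_{j\ge0}\mathrm{Hom}_G(U,\mathfrak n^{k-2j})\otimes\hbar^jR\Big),\qquad \widehat{\mathrm{Sk}}(H)=\varprojlim_k\mathrm{Sk}(H)/F^k .$$

The quotients $\mathrm{Sk}(H)/F^k$ are finite-dimensional. Hence $s$ extends to a continuous surjection $\widehat{\mathcal O}^{\mathfrak g}[\![\hbar]\!]\to\widehat{\mathrm{Sk}}(H)$.

### 4.2. The classical limit

**Lemma 4.3.** *There is a filtered equivalence $S(H;U)/\hbar\simeq C^*(\mathfrak g,\mathrm{Hom}(U,\widehat{\mathcal O}))$, where the weight is cochain degree plus $\mathfrak n$-adic order. Under it, $\mathrm{tr}\,s(f)$ reduces to the Taylor series of $f$.*

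*Proof.* Put $B=C^*(\mathfrak g)$. Since $B$ is commutative, $\int_NB=N\otimes B$, and excision is the pushout formula for this tensor. Each point of $N$ gives a map $B\to N\otimes B$. Base change along these maps turns a $B$-module into a local system on $N$. The gluing map of §3.1 pairs a module with its dual at a common point. The trace of a graph is therefore the contraction of its coupons, using parallel transport along its edges.

To compute the transport, let $\mathfrak g\oplus\mathfrak g$ act on $G$ by left and right translation, and put
$$J=C^*\big(\mathfrak g\oplus\mathfrak g,\widehat{\mathcal O}(G)\big).$$
Restricting to the diagonal and evaluating at the identity gives a factorization $B\otimes B\to J\to B$ of the multiplication.

The algebra $\mathrm{gr}\,J$ is freely generated over $\mathrm{gr}(B\otimes B)$ by coordinates on $G$. Their differentials are the differences of the two sets of ghosts. Thus $J\to B$ is a filtered equivalence, and $J$ is a semifree model for the tensor of $B$ with an interval.

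The matrix-valued function $g\mapsto g|_V$ is an isomorphism between the two base changes of $C^*(\mathfrak g,V)$ to $J$. It restricts to the identity over $B$, so it represents transport along the interval.

Now $H$ retracts onto a wedge of $n$ circles. Hence
$$H\otimes B\simeq J^{\otimes n}\otimes_{B^{\otimes2n}}B=C^*(\mathfrak g,\widehat{\mathcal O}),$$
and transport around the $i$th circle is the matrix $g_i|_V$. Contracting these matrices with the coupon $f$ gives the matrix coefficient that $f$ defines. ∎

### 4.3. Continuity of the trace

**Lemma 4.4.** *The trace maps $F^k\mathrm{Sk}(H;U)$ into $F^kH^0S(H;U)$.*

*Proof.* Stack two copies of $H$ in the direction of $[0,1]$. Each of the two embeddings $H\to H$ is isotopic to the identity, and so is a framed embedding. Slide the two marked discs into a row, and regard them as a single disc colored by the tensor product. We get a product
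$$*\colon\mathrm{Sk}(H;U_1)\otimes\mathrm{Sk}(H;U_2)\to\mathrm{Sk}(H;U_1\otimes U_2).$$
By Proposition 3.1, the trace carries this product to the one induced by a filtered map $S(H;U_1)\otimes S(H;U_2)\to S(H;U_1\otimes U_2)$.

The graph $s(f_1)*s(f_2)$ has two parallel strands along each band. Fusing them expresses it as $s(\beta\circ(f_1\otimes f_2))$, where $\beta$ is a composite of structure maps of $\mathcal C$ that shuffles the legs. An element of $\mathfrak g$ acting on one leg differentiates a matrix coefficient along an invariant vector field. Property (∗) therefore gives
$$s(f_1)*s(f_2)=s\Big(f_1f_2+\sum_{j\ge1}\hbar^jB_j(f_1,f_2)\Big),\tag{4.1}$$
where $B_j$ is a bidifferential operator of total order at most $2j$.

We now argue by induction on $k$, for all $U$ at once. The case $k=0$ is trivial. For $k=1$, Lemma 4.3 shows that $\mathrm{gr}^0S(H;U)=U^*$, and that the image of $\mathrm{tr}\,s(f)$ there is the value of $f$ at the identity. This proves the case $k=1$.

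Let $k\ge2$. By induction the claim holds on $\hbar F^{k-2}$, so it suffices to treat $s(f)$ for $f\colon U\to\mathfrak n^k$. By complete reducibility, $f$ lifts along the surjection $\mathfrak n\otimes\mathfrak n^{k-1}\to\mathfrak n^k$. Hence $f=(f_1f_2)\circ a$ for equivariant maps
$$a\colon U\to U_1\otimes U_2,\qquad f_1\colon U_1\to\mathfrak n,\qquad f_2\colon U_2\to\mathfrak n^{k-1},$$
with $U_1$ and $U_2$ finite-dimensional.

Each $B_j(f_1,f_2)$ takes values in $\mathfrak n^{k-2j}$. By (4.1),
$$s(f)-\big(s(f_1)*s(f_2)\big)\circ a\in\hbar F^{k-2}.$$
By induction, the traces of $s(f_1)$ and $s(f_2)$ lie in $F^1$ and $F^{k-1}$. The trace of their product therefore lies in $F^k$, and so does the trace of $s(f)$. ∎

*Proof of Proposition 4.1.* In exponential coordinates, $\widehat{\mathcal O}$ is a product of finite-dimensional $\mathfrak g$-modules. Hence
$$H^*(\mathfrak g,\widehat{\mathcal O})=H^*(\mathfrak g)\otimes\widehat{\mathcal O}^{\mathfrak g}.$$
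Let $i$ be $0$ or $d$. By Lemmas 2.1 and 4.3, the module $H^i(\int_HA)$ is complete and torsion-free, with reduction $\widehat{\mathcal O}^{\mathfrak g}\otimes H^i(\mathfrak g)$.

By Lemma 4.4, the maps $\mathrm{tr}$ and $\mathrm{tr}_\Omega$ extend to continuous maps
$$\widehat{\mathcal O}^{\mathfrak g}[\![\hbar]\!]\twoheadrightarrow\widehat{\mathrm{Sk}}(H)\to H^i\Big(\int_HA\Big).$$
By Lemma 4.3 and continuity, the composite reduces modulo $\hbar$ to $f\mapsto f$ for $i=0$, and to $f\mapsto f\Omega$ for $i=d$. The composite is thus bijective, and so both arrows are bijective. They are homeomorphisms by linear compactness. ∎

## 5. Attaching handles

This section proves Theorem 1.1. Write $M$ as a handlebody $H$ with $r$ two-handles attached, together with one 3-handle if $M$ is closed.

By general position, $\mathrm{Sk}(H)\to\mathrm{Sk}(M)$ is surjective. Let $F^k\mathrm{Sk}(M)$ be the image of $F^k\mathrm{Sk}(H)$, and put
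$$\widehat{\mathrm{Sk}}(M)=\varprojlim_k\mathrm{Sk}(M)/F^k.$$
We will see that the topology does not depend on $H$. By Lemma 4.4 and naturality, both $\mathrm{tr}$ and $\mathrm{tr}_\Omega$ extend continuously to $\widehat{\mathrm{Sk}}(M)$.

### 5.1. Handle slides

Shrink $H$ away from its boundary. In the vacated collar, attach one small trivial 1-handle near each of the $r$ attaching curves. This gives a handlebody $H'$ and an embedding $i_0\colon H'\to H$.

Now slide each new 1-handle once across the core of the corresponding 2-handle, so that it returns to the collar. This isotopy in $M$ ends at a second embedding $i_1\colon H'\to H$, and it fixes a base point.

Frame $H'$ by pulling back along $i_0$. The isotopy makes $i_1$ a framed embedding, and it joins the two composites $H'\to M$ through framed embeddings.

**Lemma 5.1.** *The following sequence is exact:*
$$H^d\Big(\int_{H'}A\Big)\xrightarrow{\,i_{1*}-i_{0*}\,}H^d\Big(\int_HA\Big)\longrightarrow H^d\Big(\int_MA\Big)\longrightarrow0.$$

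*Proof.* Suppose first that there is no 3-handle. Let $X$ be the cofiber of $i_{1*}-i_{0*}\colon\int_{H'}A\to\int_HA$. The isotopy defines a map $X\to\int_MA$, whose cofiber we call $Y$. We claim that $\overline{\mathrm{gr}}\,Y$ has cohomology only in degrees $\le d-2$.

Put $W_0=H_1(H)\otimes\mathfrak g^*$ and $W_1=H_2(M,H)\otimes\mathfrak g^*$. For $N=H'$, $H$, and $M$, the complex $\widetilde C_*(N)\otimes\mathfrak g^*[-1]$ is, respectively,
$$W_0\oplus W_1,\qquad W_0,\qquad W=(W_1\xrightarrow{\partial}W_0).$$
Here $W$ lies in degrees $-1$ and $0$. The two embeddings induce
$$i_0(a,b)=a,\qquad i_1(a,b)=a+\partial b.$$
The isotopy sweeps each new loop once across its 2-cell, so it induces the homotopy $(a,b)\mapsto b$.

These are precisely the first two levels of the Dold–Kan simplicial vector space $W_{(p)}=W_0\oplus W_1^{\oplus p}$, together with their map to the realization $W$. The functor $\mathrm{Sym}$ preserves geometric realizations. Thus $\mathrm{Sym}\,W$ is the complex
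$$\cdots\to\mathrm{Sym}\,W_{(2)}\to\mathrm{Sym}\,W_{(1)}\to\mathrm{Sym}\,W_{(0)}.$$
By (2.1), $\overline{\mathrm{gr}}\,X$ is the subcomplex formed by the last two terms, tensored with $\mathrm{Sym}(\mathfrak g^*[-1])$. The remaining terms lie in degrees $\le-2$, and $\mathrm{Sym}(\mathfrak g^*[-1])$ lies in degrees $\le d$. This proves the claim.

Lemma 2.1 now gives $H^{d-1}(Y)=H^d(Y)=0$, so $H^d(X)\cong H^d(\int_MA)$. Since $H^{d+1}(\int_{H'}A)=0$, the group $H^d(X)$ is the cokernel of $i_{1*}-i_{0*}$.

If $M$ is closed, apply this argument to $M^\circ$. The 3-handle adds generators of degree $-2$ to (2.1). The cofiber of $\int_{M^\circ}A\to\int_MA$ therefore has cohomology in degrees $\le d-2$, and this map is an isomorphism on $H^d$. ∎

### 5.2. Comparison with the skein module

*Proof of Theorem 1.1.* The trace was constructed in Proposition 3.1. The vanishing above degree $d$ is Lemma 2.4.

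Use Proposition 4.1 to identify $\widehat{\mathrm{Sk}}(H)$ with $H^d(\int_HA)$. The map induced by $H\subset M$ then factors as
$$H^d\Big(\int_HA\Big)\xrightarrow{\ p\ }\widehat{\mathrm{Sk}}(M)\xrightarrow{\ \mathrm{tr}_\Omega\ }H^d\Big(\int_MA\Big).$$
The map $p$ is continuous. It is surjective because it is a limit of surjections of finite-dimensional spaces. By Lemma 5.1, the composite is surjective, and its kernel is the image of $i_{1*}-i_{0*}$.

For a graph $\Gamma\subset H'$, the graphs $i_0\Gamma$ and $i_1\Gamma$ are isotopic in $M$. So $p\circ(i_{1*}-i_{0*})$ vanishes on the image of $\mathrm{Sk}(H')$ in $H^d(\int_{H'}A)$. That image is dense by Proposition 4.1, so $p\circ(i_{1*}-i_{0*})=0$.

Thus $p$ and the composite are surjections with the same kernel, and $\mathrm{tr}_\Omega$ is bijective. This proves (1). Since $\mathrm{tr}_\Omega$ is a homeomorphism, the topology on $\mathrm{Sk}(M)$ is independent of $H$.

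If $\partial M\ne\emptyset$, the identity $\mathrm{tr}_\Omega=\Omega\cdot\mathrm{tr}$ shows that $\mathrm{tr}$ is split injective.

Suppose also that $H_2(M;\mathbb Q)=0$. Choose a handlebody in $M$ whose cores form a basis of $H_1(M;\mathbb Q)$. Its inclusion is a rational homology equivalence, so it induces an equivalence on $\int A$. Multiplication $\Omega\colon H^0\to H^d$ is bijective for the handlebody, by Proposition 4.1, and hence it is bijective for $M$. This proves (2). ∎

Every oriented 3-manifold admits a framing. Theorem 1.1 and Lemma 2.4 therefore have a consequence purely in skein theory, reminiscent of Stallings' theorem on nilpotent quotients.

**Corollary 5.2.** *An orientation-preserving embedding of compact connected 3-manifolds that is a rational homology equivalence induces an isomorphism of completed skein modules. In particular, if $M$ is a rational homology sphere, then $\widehat{\mathrm{Sk}}(M^\circ)$ is free of rank one on the empty skein.*

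## 6. Wilson loops in rational homology spheres

By Corollary 5.2, a rational homology sphere has only one continuous skein invariant taking the value $1$ on the empty graph. To prove Theorem 1.2, we show that the surgery formula defines such an invariant.

### 6.1. The perturbative Reshetikhin–Turaev invariant

Present $M^\circ$ by surgery on a framed link $L$ in the cube. Let $L$ have $m$ components and linking matrix $(\ell_{ij})$, which is invertible. Pull a small arc of each component through the top face and discard it, leaving a tangle $L'$.

Let $\Gamma$ be a closed ribbon graph in the complement of $L'$. The Kontsevich integral of $L'\cup\Gamma$, followed by the weight system, gives an element
$$u(\Gamma)\in U(\mathfrak g)^{\otimes m}[\![\hbar]\!].$$
We normalize it so that its trace, on any coloring of $L$, is $\mathrm{RT}(L\cup\Gamma)$. Up to fixed duality maps, it acts on the colors by $\mathrm{RT}(L'\cup\Gamma)$. Finite-dimensional modules separate the elements of $U(\mathfrak g)^{\otimes m}$. Hence $u(\Gamma)$ depends only on the skein class of $\Gamma$ in the complement of $L'$.

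Let $\nu$ be the central element given by the Kontsevich integral of the unknot. It acts on an irreducible module $V$ by $\dim_qV/\dim V$. Let $\chi\colon\mathrm{Sym}\,\mathfrak g\to U(\mathfrak g)$ be symmetrization. As a function of $y\in(\mathfrak g^*)^m$, write
$$\chi^{-1}\big(\nu^{\otimes m}u(\Gamma)\big)=e^{\hbar\ell(y)/2}P_\Gamma(y),\qquad \ell(y)=\sum_{i,j}\ell_{ij}\,t(y_i,y_j).$$

Give $\hbar$ weight $2$ and the coordinates of $y$ weight $-1$. Call a series *admissible* if it has no terms of negative weight, and only finitely many terms of each weight.

The series $P_\Gamma$ is admissible. Indeed, the exponential factor accounts for all struts with both ends on $L'$ [BGRT]. Consider a remaining Jacobi diagram with $v$ trivalent vertices and $a$ legs on $\Gamma$. It contributes in weights at least $v+a$, and it has at most $3v+a$ legs on $L'$.

The formal Gaussian expectation is
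$$\langle P\rangle=\exp\Big(-\frac1{2\hbar}\ell^{-1}(\partial)\Big)P\,\Big|_{y=0},$$
where $\ell^{-1}$ is the inverse quadratic form. It does not lower weight, so it takes admissible series to $R$. Moreover $\langle P_\emptyset\rangle\in1+\hbar R$. We set
$$Z_M(\Gamma)=\langle P_\Gamma\rangle/\langle P_\emptyset\rangle .$$
For a link $K$ colored by $V$, this is the invariant $Z_V(K\subset M)$ of the introduction.

The same integral can be performed on Jacobi diagrams, by gluing legs with the inverse linking matrix. The weight system turns this gluing into $\langle-\rangle$. We need the following published result.

**Theorem 6.1** ([BGRT]; [CHM, §3.5]; see [Mas, §2.3] for rational homology cubes). *Let $\gamma$ be a framed oriented tangle in the cube, with parenthesized endpoints, disjoint from $L$. Take the Kontsevich integral of $L\cup\gamma$, with an extra factor $\nu$ on each component of $L$, and form its diagrammatic Gaussian integral along $L$. After multiplication by a unit depending only on the linking matrix of $L$, the resulting series of Jacobi diagrams on $\gamma$ is an invariant of the tangle $\gamma$ in the surgered cube.*

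This series is the *Kontsevich–LMO invariant* of $\gamma$.

### 6.2. Identification with the trace

**Lemma 6.2.** *The formula for $Z_M$ defines a continuous $R$-linear map $\mathrm{Sk}(M^\circ)\to R$.*

*Proof.* The complement $E$ of $L'$ is also the complement of a neighborhood of a 1-complex in $M^\circ$. By general position, any graph and any skein relation can be moved into $E$. An isotopy in $M^\circ$ between graphs in $E$ breaks into isotopies in $E$ and moves of one further kind. In such a move, a short arc of an edge crosses the 1-complex inside a small ball.

We already know that $Z_M$ is a skein invariant in $E$. Consider a crossing move from $\Gamma$ to $\Gamma'$. Drag all the coupons to a layer at the bottom of the cube, staying in $E$ and avoiding the small ball. Then
$$\Gamma=\gamma\circ f,\qquad\Gamma'=\gamma'\circ f,$$
where $f$ lies in the bottom layer, and $\gamma,\gamma'$ are tangles that are isotopic in the surgered cube above it. Theorem 6.1 gives $Z_M(\Gamma)=Z_M(\Gamma')$. So $Z_M$ is defined on $\mathrm{Sk}(M^\circ)$.

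For continuity, isotope the handlebody $H\subset M^\circ$ so that its square lies in the bottom layer. Its bands then follow a tangle $\gamma$ consisting of $n$ arcs. Apply the weight system to the Kontsevich–LMO invariant of $\gamma$, and divide by its value for the empty tangle. The result is a series
$$\sum_j\hbar^ju_j,\qquad u_j\in U(\mathfrak g)^{\otimes n},$$
which is independent of the colors. For $f\in\mathcal O^G$ we have
$$Z_M(s(f))=\sum_j\hbar^j\,(u_jf)(1).$$
Each functional $f\mapsto(u_jf)(1)$ vanishes on a power of $\mathfrak n$. Hence, for every $a$, we have $Z_M(F^k)\subset\hbar^aR$ once $k$ is large. ∎

*Proof of Theorem 1.2.* The inclusion of a ball in $M^\circ$ is a rational homology equivalence. Lemma 2.4 gives $A\simeq\int_{M^\circ}A$, and so $H^0(\int_{M^\circ}A)=R$.

By Theorem 1.1(2), the trace is an isomorphism $\widehat{\mathrm{Sk}}(M^\circ)\to R$. It sends the empty graph to $1$. Every ribbon graph therefore satisfies
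$$\Gamma=\mathrm{tr}(\Gamma)\cdot\emptyset\quad\text{in }\widehat{\mathrm{Sk}}(M^\circ).$$
By Lemma 6.2, $Z_M$ extends $R$-linearly to the completion, and $Z_M(\emptyset)=1$. Applying it to this equation gives $Z_M(\Gamma)=\mathrm{tr}(\Gamma)$.

For closed $M$, the last paragraph of the proof of Lemma 5.1 gives
$$H^d\Big(\int_MA\Big)\cong H^d\Big(\int_{M^\circ}A\Big)=R\,\Omega.$$
Under this isomorphism, $\mathrm{tr}_\Omega(\Gamma)=\mathrm{tr}(\Gamma)\,\Omega=Z_M(\Gamma)\,\Omega$. ∎

### 6.3. Reduction to the Cartan subalgebra

We adapt the computation of [KLO] to the presence of the link $K$.

*Proof of Corollary 1.3.* Here $\ell(y)=\sum f_i|y_i|^2$. Let
$$j(x)=\det\frac{\sinh(\mathrm{ad}\,x/2)}{\mathrm{ad}\,x/2},\qquad\Upsilon=\chi\circ j^{1/2}(\partial).$$
The map $\Upsilon$ is an equivariant linear isomorphism. For an invariant polynomial $p$, the central element $\Upsilon(p)$ acts on $V(\lambda)$ by $p(\lambda)$ [Duf].

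Differentiating $e^{\hbar\ell/2}P$ replaces $P$ by $(\partial+\tfrac\hbar2\partial\ell)P$. This operation raises weight by at least one. By integration by parts, its output has Gaussian expectation zero. Since $j^{-1/2}$ has constant term $1$, it follows, as in [BL], that
$$\Upsilon^{-1}\big(\nu^{\otimes m}u(K)\big)=e^{\hbar\ell/2}P',$$
where $P'$ is admissible and $\langle P'\rangle=\langle P_K\rangle$.

The form $\ell$ is invariant under $G^m$, acting separately on each variable. We may therefore replace $P'$ by its invariant part $\overline P$ without changing the expectation.

Put $D(\lambda)=\prod_i\dim V(\lambda_i)$. The invariant part of an element of $U(\mathfrak g)$ acts on an irreducible module by the normalized trace of that element. Hence
$$e^{\hbar\ell(\lambda)/2}\,\overline P(\lambda)=D(\lambda)^{-2}\,\mathrm{RT}(L\cup K)\prod_i\dim_qV(\lambda_i).$$
Removing the framings of $L$ with the formula for $\theta$, we find
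$$\mathrm{RT}(L^0\cup K)\prod_i\dim_qV(\lambda_i)=e^{\hbar|\rho|^2\sum f_i/2}\,D(\lambda)^2\,\overline P(\lambda).$$
In particular, the left side has coefficients polynomial in $\lambda$, and its Gaussian expectation is a well-defined Laurent series.

The polynomial $D^2$ is proportional to the Jacobian in the Weyl integration formula. That formula gives
$$\langle\overline P\rangle=\langle D^2\overline P\rangle_{\mathfrak h}\big/\langle D^2\rangle_{\mathfrak h}.$$
So the numerator in Corollary 1.3 is $\langle P_K\rangle$ times a nonzero factor that does not depend on $K$. Divide by the case $K=\emptyset$ and apply Theorem 1.2. ∎

**Example 6.3.** Take $\mathfrak g=\mathfrak{sl}_2$, with roots of square length $2$, and put $q=e^\hbar$. Let $M$ be the lens space obtained by surgery on the unknot with framing $p\neq0$. Let $K$ be a zero-framed meridian of this unknot, colored by $\mathbb C^2$.

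Color the surgery curve by the $n$-dimensional representation, and write $[n]=(q^{n/2}-q^{-n/2})/(q^{1/2}-q^{-1/2})$. Then
$$\mathrm{RT}(L^0)=[n],\qquad\mathrm{RT}(L^0\cup K)=[2n],\qquad\langle q^{an}\rangle_{\mathfrak h}=q^{-a^2/p}.$$
Corollary 1.3 gives
$$\int_{K\subset M^\circ}\mathrm{tr}(\mathbb C^2)=\frac{q^{-9/(4p)}-q^{-1/(4p)}}{q^{-1/p}-1}=q^{-3/(4p)}\big(q^{1/(2p)}+q^{-1/(2p)}\big).$$
For $p=1$ this is the invariant of the unknot with framing $-1$, as blowing down requires. For $|p|>1$, the knot generates $H_1(M;\mathbb Z)$ and lies in no ball.
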